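\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\eps{\varepsilon}
\def\cS{\mathcal S}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\title{Evans--Krylov and Schauder theorems for fully nonlinear equations on finite and infinite dimensional state spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $C^{2+\alpha}$ estimates, with exponent and constants independent of the dimension, for convex fully nonlinear equations whose diffusion matrices stay at bounded Hilbert--Schmidt distance from the identity. The distance need not be small. It follows that Bellman equations with controlled diffusion, built on the Gross Laplacian of a Hilbert space, have unique classical solutions. It also follows that the optimal transport map between two log-Lipschitz perturbations of a Gaussian measure has a derivative which is H\"older continuous of every order less than one in Hilbert--Schmidt norm, uniformly in the dimension and on the Wiener space.
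\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is maximal H\"older regularity for fully nonlinear equations of second order, in a form that does not depend on the dimension of the state space. We consider the evolution equation
\begin{equation}\label{evol}
\partial_tu+\tfrac12\Delta u+F(t,x,D^2u)=f,
\end{equation}
with time running backwards, and the stationary equation
\begin{equation}\label{staz}
\lambda u-\tfrac12\Delta u-F(x,D^2u)=f .
\end{equation}
The state space is either $\R^n$, and then the estimates must be uniform in $n$, or a separable Hilbert space. In the latter case $\frac12\Delta$ is the Gross Laplacian and derivatives are taken along the Cameron--Martin space $H$.

For $F=0$ the Schauder theory of these equations is part of the theory of generalized Mehler semigroups of Lunardi and R\"ockner \cite{LR}. They propose, as a later step, to perturb the second order part in a ``geometrically comparable'' way. Here the perturbation may depend on the unknown Hessian. We assume that $F$ is convex in the matrix variable $M$, and that $b=2D_MF$ satisfies
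\begin{equation}\label{struct}
I+b\ge\nu I,\qquad \|b\|\le K,
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm. The constants $\nu>0$ and $K>0$ are arbitrary. By the Feldman--H\'ajek theorem, a Hilbert--Schmidt condition on $b$ is what keeps the Gaussian measures with covariances $t(I+b)$ and $tI$ equivalent in infinite dimension.

There are two main examples.

\smallskip
(a) Bellman equations, $F(x,M)=\sup_j\{\frac12\Tr(b_j(x)M)+c_j(x)\}$. They arise when the covariance of the noise is controlled.

\smallskip
(b) The Monge--Amp\`ere equation for the optimal transport between measures $e^{-f}\gamma$ and $e^{-g}\gamma$, where $\gamma$ is the standard Gaussian measure. Its nonlinearity is the logarithm of the Carleman--Fredholm determinant. Here \eqref{struct} is not given in advance and has to be proved.

\smallskip
Our results are the following.

\smallskip
(i) There is $\alpha_0=\alpha_0(\nu,K)>0$ such that, for $\alpha\le\alpha_0$ and $\alpha$-H\"older data, the Hessian of a solution of \eqref{evol} is bounded and $\alpha$-H\"older continuous in Hilbert--Schmidt norm, with constants independent of $n$. If $D_MF$ is Lipschitz in $M$, every $\alpha<1$ is allowed (Theorems \ref{Th:main} and \ref{Th:sup}).

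(ii) On a Hilbert space, the Bellman equation \eqref{staz} has a unique classical solution, and $D^2_Hu$ is bounded and H\"older continuous in Hilbert--Schmidt norm (Theorem \ref{Th:Gross}).

(iii) If $f$ and $g$ are $\Lambda$-Lipschitz, the Brenier map $T$ from $e^{-f}\gamma$ to $e^{-g}\gamma$ satisfies
$$\|DT(x)-I\|\le C(\Lambda),\qquad \|DT(x)-DT(y)\|\le C(\Lambda,\alpha)|x-y|^\alpha\quad\text{for every }\alpha\in(0,1),$$
in every dimension and on the Wiener space (Theorems \ref{Th:MA} and \ref{Th:Wiener}).

\smallskip
In a fixed dimension, (i) is the theorem of Evans \cite{Ev} and Krylov \cite{Kr}, in the form given to it by Safonov, Caffarelli and Wang \cite{Sa,C1,Wa}. These proofs, and the later one in \cite{CS}, use the Krylov--Safonov inequality. They depend on Lebesgue measure and on covering arguments, and give exponents that depend on $n$.

In infinite dimension, Schauder estimates are known for linear equations; see \cite{CDP,ABGP,CL,LR}. Hilbert--Schmidt bounds on the Hessian go back to Priola and Zambotti \cite{PZ}. Fully nonlinear equations have been treated by viscosity methods \cite{Li,FGS}, which in favourable cases give $C^{1,1}$ regularity. We know of no earlier $C^{2+\alpha}$ theorem for them.

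For optimal transport, the model of a dimension-free estimate is Caffarelli's contraction theorem \cite{C2}, which needs convexity. On the Wiener space the optimal map was constructed by Feyel and \"Ust\"unel \cite{FU}, and integral bounds on its derivative were proved by Bogachev and Kolesnikov \cite{BK}. Fathi, Mikulincer and Shenfeld \cite{FMS} asked whether the Brenier map onto a log-Lipschitz perturbation of $\gamma$ has a dimension-free Lipschitz constant. To our recollection a positive answer was announced in 2026 by M.~Gw\'o\'zd\'z; we have not consulted that work. We need this Lipschitz bound and prove it in Lemma \ref{Le:op}, but claim no novelty for it. The new statements in (iii) are the pointwise Hilbert--Schmidt bound and the continuity of $DT$.

The core of the paper is Proposition \ref{Pr:EK}, whose proof uses no Harnack inequality. As in the work of Evans and Krylov, convexity makes certain combinations of second derivatives subsolutions. Taken together, they show that along the optimal diffusion the Hessian is almost constant at most time scales. We then pull the diffusion towards the Brownian motion by a drift of bounded entropy, a device borrowed from generalized couplings \cite{KS}. This identifies the constant as a Gaussian average of the Hessian, and Gaussian averages are regular in every dimension. Variable coefficients are then handled by a version of the comparison method of \cite{Sa,C1}.

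The exponent $\alpha_0$ that we obtain is very small. We do not treat drifts given by unbounded operators, and in (iii) we do not treat merely H\"older continuous $f$ and $g$.

Section \ref{S2} contains notation and Gaussian estimates, and Section \ref{S3} the general theorems. The examples are in Section \ref{S4} for finite dimension and in Section \ref{S5} for infinite dimension.

\section{Notation and preliminaries}\label{S2}

Until Section \ref{S5} the state space is $\R^n$. Vectors and tensors carry their Euclidean norms. In particular, on the space $\cS$ of symmetric matrices, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert--Schmidt norm and product. We let $W$ be a standard Brownian motion with filtration $(\mathcal F_t)$, and put $P_s\phi(x)=\E\phi(x+W_s)$. For finite $p$, $\|\cdot\|_p$ is the norm of $L^p(\P)$. Constants $C$ may depend on $\nu$, $K$ and the exponents involved, \emph{but never on $n$}.

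Let $\cB$ be the convex set of all $b\in\cS$ satisfying \eqref{struct}. Let $\cG$ be the class of convex functions $G:\cS\to\R$ whose subgradients belong to $\frac12\cB$. This class is stable under mollification and under $G\mapsto G(M_0+c\,\cdot)/c$, for $c>0$. If $b_r$ is an adapted $\cB$-valued process and $\sigma_r=(I+b_r)^{1/2}$, then $\|\sigma_r-I\|\le K$. The Burkholder inequality in Hilbert space gives
\begin{equation}\label{BDG}
\Big\|\int_s^t(\sigma_r-I)\,dW_r\Big\|_p\le C_p\sqrt{t-s}.
\end{equation}

For a function $\phi$ on $[0,\tau]\times\R^n$ with values in a normed space, we set
$$\osc\phi(t,x;r)=\sup\big\{\E|\phi(t+s,x+h+W_s)-\phi(t,x)|:\ |h|\le r,\ 0\le s\le r^2\wedge(\tau-t)\big\},$$
$$[\phi]_\alpha=\sup_{t,\,x,\,0<r\le1}r^{-\alpha}\osc\phi(t,x;r),\qquad
[\phi]'_\alpha=\sup_{t,\,x,\,0<|h|\le1}\frac{|\phi(t,x+h)-\phi(t,x)|}{|h|^\alpha}.$$
Thus $[\phi]'_\alpha\le[\phi]_\alpha$, and $[\phi]_\alpha$ also measures continuity along Brownian paths. For time independent functions we take $\tau=\infty$. In fixed dimension, finiteness of $[\phi]_\alpha$ is equivalent to uniform parabolic H\"older continuity at distances at most $1$.

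A function $\ell\ge0$ on $\R^n$ is called \emph{moderate} if $\ell(x+h)\le(1+|h|)^2\ell(x)$ for all $x$, $h$. If $\ell$ is moderate, so is $P_s\ell$. For $\phi$ of at most quadratic growth,
$$\phi^\sharp(x)=\sup_h\frac{|\phi(x+h)|}{(1+|h|)^2}$$
is the least moderate majorant of $|\phi|$. For functions of $(t,x)$ the operation $\sharp$ acts on $x$. Subdividing a segment gives
\begin{equation}\label{subdiv}
|\phi(t,x+h)-\phi(t,x)|\le(1+|h|)\sup_y\osc\phi(t,y;1).
\end{equation}

\begin{Lemma}\label{Le:Gauss}
Let $0<s\le1$.
\begin{itemize}
\item[(i)] If $\ell$ is moderate and $p\ge1$, then $\|\ell(x+W_s)\|_p\le e^{2p}P_s\ell(x)$.
\item[(ii)] If $\phi$ has polynomial growth and takes values in a Euclidean space, then for $k\ge1$ and every constant $c$,
$$\|D^kP_s\phi(x)\|\le\sqrt{k!}\;s^{-k/2}\|\phi(x+W_s)-c\|_2 .$$
\end{itemize}
\end{Lemma}
\begin{proof}
Unless $\ell\equiv0$, the function $\log\ell$ is $2$-Lipschitz. Gaussian concentration bounds $\|\ell(x+W_s)\|_p$ by $e^{2p}\exp\E\log\ell(x+W_s)$, and Jensen's inequality gives (i). Statement (ii) is Bessel's inequality for the Hermite polynomials of degree $k$.
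\end{proof}

\begin{Lemma}\label{Le:lin}
Let $b\in\cB$, $\sigma=(I+b)^{1/2}$ and $0<\tau\le1$. Let $\phi$ be bounded and continuous, with values in a Euclidean space, and put $v(t,x)=\E\phi(x+\sigma W_{\tau-t})$. Then
$$\osc v(0,x;r)\le Cr\tau^{-1/2}P_\tau\phi^\sharp(x),\qquad r^2\le\tau/2 .$$
\end{Lemma}
\begin{proof}
Put $\ell(t,\cdot)=P_{\tau-t}\phi^\sharp$ and $R_t=(\sigma-I)W_t$. Apply Lemma \ref{Le:Gauss}(ii) after a linear change of variables, and then \eqref{BDG} and Lemma \ref{Le:Gauss}(i). For $t\le\tau/2$ this gives
$$\|Dv(t,y)\|\le(\nu(\tau-t))^{-1/2}\|\phi(y+\sigma W_{\tau-t})\|_2\le C\tau^{-1/2}\ell(t,y).$$
Since $v(t,x+\sigma W_t)$ is a martingale, It\^o's isometry yields
$\|v(s,x+\sigma W_s)-v(0,x)\|_2\le C(s/\tau)^{1/2}\ell(0,x)$ for $s\le\tau/2$. Moreover,
$$|v(s,x+h+W_s)-v(s,x+\sigma W_s)|\le C\tau^{-1/2}\ell(s,x+W_s)(1+|h|+|R_s|)^2(|h|+|R_s|).$$
Taking expectations completes the proof.
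\end{proof}

\begin{Lemma}\label{Le:heat}
Let $\alpha\in(0,1)$ and let $f$ be real and continuous on $[0,1]\times\R^n$, with $[f]'_\alpha<\infty$. Then $u_1(t,\cdot)=-\int_t^1P_{\tau-t}f(\tau,\cdot)\,d\tau$ solves $\partial_tu_1+\frac12\Delta u_1=f$, and
$$\|D^2u_1\|_\infty+[D^2u_1]_\alpha\le C[f]'_\alpha .$$
\end{Lemma}
\begin{proof}
That $u_1$ is a classical solution is standard. Let $[f]'_\alpha=1$, $0<s\le1$, and $\phi=f(\tau,\cdot)$. Then $|\phi(x)-\phi(y)|\le s^{\alpha/2}+s^{(\alpha-1)/2}|x-y|$. Hence $\phi$ is within $s^{\alpha/2}$ of the Lipschitz function $\inf_y\{\phi(y)+s^{(\alpha-1)/2}|\cdot-y|\}$. The Gaussian Poincar\'e inequality and Lemma \ref{Le:Gauss}(ii) give $\|D^kP_s\phi\|\le Cs^{(\alpha-k)/2}$ for $k=2,3$. This bounds $D^2u_1$.

To estimate $\osc D^2u_1(t,x;r)$, split the integral at $\tau=t+2r^2$. The first part contributes at most $Cr^\alpha$. For $\tau\ge t+2r^2$, the function $V(t',\cdot)=D^2P_{\tau-t'}f(\tau,\cdot)$ is a martingale along $W$, and $\|DV\|\le C(\tau-t)^{(\alpha-3)/2}$ for $t'\in[t,t+r^2]$. So $\osc V(t,x;r)\le Cr(\tau-t)^{(\alpha-3)/2}$. Integration in $\tau$ gives $Cr^\alpha$ again.
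\end{proof}

We use three classical results, only qualitatively. Their constants and the exponent $\alpha'>0$ depend on $n$.

\smallskip
(F1) Classical solutions of convex, uniformly parabolic equations $\partial_tv+\Psi(t,x,D^2v)=0$ satisfy interior $C^{1+\alpha'/2,2+\alpha'}$ estimates, provided $\Psi(\cdot,\cdot,M)$ is H\"older continuous with constant $O(1+\|M\|)$ \cite{Wa}.

(F2) Let $G\in\cG$ be smooth, with bounded derivatives of all positive orders, and let $D^2\phi$ be bounded and uniformly H\"older continuous. Then the problem
\begin{equation}\label{hom}
\partial_tw+\tfrac12\Delta w+G(D^2w)=0\quad\text{in }[0,1]\times\R^n,\qquad w(1,\cdot)=\phi,
\end{equation}
has a solution with $D^2w$ bounded and continuous. It is smooth for $t<1$, and the derivatives of $D^2w$ are bounded on $[0,t']\times\R^n$ for each $t'<1$. See \cite[Ch.~6]{Kr}; subtracting $P_1\phi$ reduces the problem to bounded terminal data.

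(F3) A uniformly elliptic Bellman equation \eqref{staz} in $\R^n$, with $\lambda>0$ and with bounded, uniformly H\"older continuous coefficients and datum, has a solution in $C_b^{2+\alpha'}(\R^n)$ \cite{Sa}.

\section{Evans--Krylov and Schauder regularity}\label{S3}

Let $\mathcal Y$ be the space of functions $G$ on $\cS$ with finite norm $\sup_M|G(M)|/(1+\|M\|)$. Our assumptions on \eqref{evol} are the following.

\begin{Hypothesis}\label{Hyp}
For every $(t,x)\in[0,1]\times\R^n$ we have $F(t,x,\cdot)\in\cG$. For some $\alpha\in(0,1)$ and $A\ge0$, the $\mathcal Y$-valued function $(t,x)\mapsto F(t,x,\cdot)$ satisfies $[F]_\alpha\le A$. The function $f$ is continuous and $[f]'_\alpha<\infty$.
\end{Hypothesis}

\subsection{Properties of the homogeneous equation and estimates}

\begin{Proposition}\label{Pr:EK}
For every $\eps>0$ there is $\rho=\rho(\eps,\nu,K)\in(0,1/2]$ with the following property. If $G$, $\phi$, $w$ are as in {\rm(F2)} and $M_0\in\cS$, then
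$$\osc D^2w(0,0;\rho)\le\eps\,P_1(D^2\phi-M_0)^\sharp(0).$$
\end{Proposition}

\begin{proof}
Subtract from $w$ a solution with constant Hessian $M_0$, and replace $G$ by $G(M_0+\cdot)-G(M_0)$. We may thus assume $M_0=0$ and $G(0)=0$. Put $M=D^2w$ and $\ell(t,\cdot)=P_{1-t}(D^2\phi)^\sharp$. If $\ell$ vanishes somewhere then $D^2\phi=0$, and Step 2 below gives $M=0$. So we may suppose $\ell>0$.

\smallskip
\emph{Step 1: submartingales.} Let $\sigma=(I+2DG(M))^{1/2}$ and $\cL=\partial_t+\frac12\Tr(\sigma^2D^2)$. Differentiating \eqref{hom} and using convexity, we get
$$\cL\,\partial_tw=0,\qquad \cL\,Dw=0,\qquad \cL\,\partial_e^2w\le0\quad(e\in\R^n).$$
Hence, whenever $B\in\cS$ and $I+B\ge0$, the bounded function
$$G(M)-\tfrac12\langle B,M\rangle=-\partial_tw-\tfrac12\Tr((I+B)M)$$
is a subsolution for $\cL$.

Fix $(t_0,x)$ with $t_0<1$. Let $X$ solve $dX_r=\sigma(r,X_r)\,dW_r$, $X_{t_0}=x$, and put
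$$Z_r=x+W_r-W_{t_0},\qquad M_r=M(r,X_r).$$
The subsolutions are submartingales along $X$. Therefore, for $t_0\le s\le r\le1$ and every bounded $\mathcal F_s$-measurable $B$ with $I+B\ge0$,
\begin{equation}\label{subm}
\E\big[G(M_r)-G(M_s)-\tfrac12\langle B,M_r-M_s\rangle\big]\ge0 .
\end{equation}

Let $M^*\in\cS$. Take $s=t_0$ and $B=2DG(M^*)-\nu E$, where $E$ is a unit matrix in the direction of $M(t_0,x)-M^*$. The convex function $G(\cdot)-G(M^*)-\langle DG(M^*),\cdot-M^*\rangle$ lies between $0$ and $K\|\cdot-M^*\|$. So \eqref{subm} gives
\begin{equation}\label{meanvalue}
\|M(t_0,x)-M^*\|\le(1+2K/\nu)\,\E\|M_r-M^*\|,\qquad t_0\le r\le1 .
\end{equation}

\emph{Step 2: moments.} Use \eqref{meanvalue} with $M^*=0$ and $r=1$, together with the bound
$\|M_1\|\le(D^2\phi)^\sharp(Z_1)(1+|X_1-Z_1|)^2$. By \eqref{BDG} and Lemma \ref{Le:Gauss}(i),
\begin{equation}\label{Mell}
\|M\|\le C\ell\quad\text{on }[0,1]\times\R^n .
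\end{equation}
In Steps 3 and 4 we normalize $\ell(t_0,x)=1$, by replacing $w$ with $w/c$ and $G$ with $G(c\,\cdot)/c$. Then $\|\ell(r,Z_r)\|_p\le C_p$. For any process $Y$,
\begin{equation}\label{mom}
\|M(r,Y_r)\|\le C\ell(r,Z_r)(1+|Y_r-Z_r|)^2 .
\end{equation}
In particular all moments of $M_r$ are bounded by constants $C_p$.

\smallskip
\emph{Step 3: at most scales $M_r$ is almost constant.} Write $m_r=(1+\|M_r\|^2)^{1/2}$ and
$$\vartheta(r)=\E\big[G(M_r)+\tfrac12m_r\big],$$
so that $|\vartheta|\le C$. With $B=-M_s/m_s$, inequality \eqref{subm} gives
$$\vartheta(r)-\vartheta(s)\ge\frac12\,\E\,\frac{m_rm_s-1-\langle M_r,M_s\rangle}{m_s}\ge\frac14\,\E\,\frac{\|M_r-M_s\|^2}{m_rm_s^2}.$$
For the last step we used $m_r^2m_s^2-(1+\langle M_r,M_s\rangle)^2\ge\|M_r-M_s\|^2$. Thus $\vartheta$ is nondecreasing, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{incr}
\E\|M_r-M_s\|\le C(\vartheta(r)-\vartheta(s))^{1/2},\qquad s\le r .
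\end{equation}
Let $\kappa\ge2$ and $\eta\in(0,1)$ be parameters, and put $t_j=\kappa^{-j}$. Among the indices $j\ge1$ with $t_{j+1}\ge t_0$, call $j$ \emph{good for $(t_0,x)$} if $\vartheta(t_j)-\vartheta(t_{j+1})\le\eta$. At most $C/\eta$ of these indices are not good.

\smallskip
\emph{Step 4: at a good scale the constant is a Gaussian average.} Put
$\overline M_j(r,\cdot)=P_{t_j-r}M(t_j,\cdot)$. We claim that, given $\eps'>0$, we can choose $\kappa$ and $\eta$, depending only on $\eps',\nu,K$, so that
\begin{equation}\label{claim}
\|M(t_0,x)-\overline M_j(t_0,x)\|\le\eps'\ell(t_0,x)\qquad\text{if $j$ is good for }(t_0,x).
\end{equation}
Write $t=t_j$ and $s=t_{j+1}=t/\kappa$. Let $Y=X$ on $[t_0,s]$, and
$$dY_r=\sigma(r,Y_r)\,dW_r-\frac\kappa t(Y_r-Z_r)\,dr,\qquad s\le r\le t .$$
The difference $R=Y-Z$ is given on $[s,t]$ by
$$R_r=e^{-\kappa(r-s)/t}R_s+\int_s^re^{-\kappa(r-r')/t}(\sigma(r',Y_{r'})-I)\,dW_{r'} .$$
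By Burkholder's inequality,
\begin{equation}\label{R}
\|R_r\|_p\le C_p\sqrt{t/\kappa},\qquad s\le r\le t .
\end{equation}

The process $Y$ solves the equation of $X$ with $dW$ replaced by $dW-\frac\kappa t\sigma^{-1}R\,1_{[s,t]}\,dr$. That equation has Lipschitz coefficients on $[t_0,t]$. By F\"ollmer's entropy bound \cite[Prop.~1]{Le}, the relative entropy of the law of $Y$ with respect to the law of $X$ is at most
$$\frac{\kappa^2}{2\nu t^2}\int_s^t\E|R_r|^2dr\le C\kappa .$$
For a path $y$ put $\xi(y)=t^{-1}\int_s^t\|M(r,y_r)-M(s,y_s)\|\,dr$. Since $j$ is good, \eqref{incr} gives $\P(\xi(X)>\eta^{1/4})\le C\eta^{1/4}$. For small $\eta$, the entropy inequality gives
$$\P(\xi(Y)>\eta^{1/4})\le\frac{C\kappa+\log2}{\log(1/(C\eta^{1/4}))} .$$
By \eqref{mom} and \eqref{R}, all moments of $M(r,Y_r)$ are bounded. So $\E\xi(Y)$ is small with $\eta$. Interpolating between the first and the seventh moment, we find
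\begin{equation}\label{delta}
\frac1t\int_s^t\E\|M(r,Y_r)-M_s\|^4\,dr\le\delta^4,
\end{equation}
where $\delta=\delta(\eta,\kappa,\nu,K)$ tends to $0$ as $\eta\to0$.

Since $\cL Dw=0$, It\^o's formula gives $Dw(t,Y_t)-Dw(s,X_s)=\int_s^tM(r,Y_r)\,dY_r$. Hence
\begin{equation}\label{affine}
Dw(t,Z_t)=Dw(s,X_s)+M_s(W_t-W_s)+\zeta,
\end{equation}
where
$$\zeta=\big[Dw(t,Z_t)-Dw(t,Y_t)\big]+M_s(R_t-R_s)+\int_s^t(M(r,Y_r)-M_s)\,dY_r .$$
By \eqref{Mell} and \eqref{R}, the first two terms have $L^2$ norm at most $C\sqrt{t/\kappa}$. By \eqref{delta} and \eqref{R}, the martingale part of the integral has $L^2$ norm at most $C\delta\sqrt t$, and its drift part at most $C\delta\sqrt{\kappa t}$. Thus
$$\|\zeta\|_2\le C\sqrt t\,(\kappa^{-1/2}+\kappa^{1/2}\delta).$$

Take the tensor product of \eqref{affine} with $(W_t-W_s)/(t-s)$ and condition on $\mathcal F_s$. Gaussian integration by parts gives
$$\overline M_j(s,Z_s)=M_s+\frac1{t-s}\,\E\big[\zeta\otimes(W_t-W_s)\,\big|\,\mathcal F_s\big].$$
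By Bessel's inequality, the Hilbert--Schmidt norm of the last term is at most $(t-s)^{-1/2}\E[|\zeta|^2|\mathcal F_s]^{1/2}$. Also, Lemma \ref{Le:lin} with $b=0$ and \eqref{Mell} give
$\E\|\overline M_j(s,Z_s)-\overline M_j(t_0,x)\|\le C\kappa^{-1/2}$. Therefore
$$\E\|M_s-\overline M_j(t_0,x)\|\le C(\kappa^{-1/2}+\kappa^{1/2}\delta).$$
Apply \eqref{meanvalue} with $M^*=\overline M_j(t_0,x)$ and $r=s$. Choosing first $\kappa$ large and then $\eta$ small proves \eqref{claim}.

\smallskip
\emph{Step 5: conclusion.} Let $J$ be an integer larger than twice the bound $C/\eta$ of Step 3, and let $\rho^2\le t_{J+1}$. For every $z=(s,y)$ with $s\le\rho^2$, some $j\le J$ is good both for $z$ and for $(0,0)$. By \eqref{claim},
$$\|M(z)-M(0,0)\|\le\eps'\big(\ell(z)+\ell(0,0)\big)+\sum_{j=1}^J\|\overline M_j(z)-\overline M_j(0,0)\| .$$
Take $y=h+W_s$ with $|h|\le\rho$, and integrate. Since $\E\ell(s,h+W_s)\le4\ell(0,0)$, Lemma \ref{Le:lin} and \eqref{Mell} give
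$$\osc M(0,0;\rho)\le\big(5\eps'+CJ\rho\,t_J^{-1/2}\big)\ell(0,0).$$
We take $\eps'=\eps/10$ and then $\rho$ small.
\end{proof}

\subsection{Schauder estimates: evolution equations}

The next lemma removes the dimension from the exponent provided by (F1).

\begin{Lemma}\label{Le:iter}
Let $\alpha,\rho\in(0,1)$. Let $\Omega:(0,1]\to[0,\infty)$ be nondecreasing, with $\Omega(r)=O(r^{\alpha'})$ for some $\alpha'>0$. Suppose that for every $\theta\in(0,\rho]$ there are $r_\theta\in(0,1/2]$ and $B_\theta\ge0$ such that
$$\Omega(\rho r)\le\tfrac14(\rho/2)^\alpha\,\Omega(2r)+2\,\Omega(2\theta r)+B_\theta r^\alpha,\qquad 0<r\le r_\theta .$$
Then, with $\theta=8^{-1/\alpha}\rho/2$, we have $\Omega(r)\le2\rho^{-\alpha}(B_\theta+r_\theta^{-\alpha}\Omega(1))\,r^\alpha$ for all $r\le1$.
\end{Lemma}
\begin{proof}
We may assume $\alpha'\le\alpha$. Take first $\theta=8^{-1/\alpha'}\rho/2$. For $\eta>0$ put $\omega(r)=r^\alpha+\eta r^{\alpha'}$, so that $S=\sup\Omega/\omega$ is finite. We have $\omega(2r)\le(2/\rho)^\alpha\omega(\rho r)$ and $\omega(2\theta r)\le\omega(\rho r)/8$. Hence
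$$S\le\max\big\{\tfrac12S+\rho^{-\alpha}B_\theta,\ (\rho r_\theta)^{-\alpha}\Omega(1)\big\}.$$
This bounds $S$ independently of $\eta$, so $\Omega(r)=O(r^\alpha)$. Now repeat the argument with $\alpha'=\alpha$.
\end{proof}

\begin{Theorem}\label{Th:main}
There is $\alpha_0=\alpha_0(\nu,K)\in(0,1)$ such that the following holds. Assume Hypothesis \ref{Hyp}, and let $u\in C^{1,2}([0,1]\times\R^n)$ solve \eqref{evol}, with $M=D^2u$ bounded. Let $x\in\R^n$, $t\le1/2$ and $r\le1/2$.
\begin{itemize}
\item[(i)] If $\alpha\le\alpha_0$, then
$$\osc M(t,x;r)\le C\big(A+(1+A)\|M\|_\infty+[f]'_\alpha\big)\,r^\alpha,\qquad C=C(\nu,K,\alpha).$$
\item[(ii)] If $\alpha\in(0,1)$ is arbitrary and $\|D_MF(t,x,M')-D_MF(t,x,M'')\|\le K_1\|M'-M''\|$ for all arguments, then $\osc M(t,x;r)\le Cr^\alpha$. Here $C$ depends only on $\nu,K,K_1,\alpha,A$ and on bounds for $\|M\|_\infty$ and $[f]'_\alpha$.
\end{itemize}
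\end{Theorem}

\begin{proof}
Let $u_1$ be given by Lemma \ref{Le:heat}. Put $M_1=D^2u_1$, $v=u-u_1$, $N=D^2v$, and
$$A_*=A(1+\|M\|_\infty)+[f]'_\alpha .$$
Writing $z=(t,x)$, we have $\partial_tv+\frac12\Delta v+F(z,N+M_1(z))=0$. Define
$$\Omega(r)=\sup_{t<1,\ x\in\R^n}\osc N\big(t,x;r\sqrt{1-t}\big),\qquad 0<r\le1 .$$
Then $\Omega(1)\le C(\|M\|_\infty+[f]'_\alpha)$. Apply (F1) to $v$ minus an affine function of $(t,x)$, on the cylinders $[t,1]\times B_{\sqrt{1-t}}(x)$. This gives $\Omega(r)=O(r^{\alpha'})$, with $\alpha'$ and the constant depending on $n$. It suffices to bound $\Omega(r)/r^\alpha$.

\smallskip
\emph{Step 1: freezing the coefficients.} Fix $z_0=(t_0,x_0)$ with $t_0<1$, let $r\le1/2$, and put $R=r\sqrt{1-t_0}$. With $G=F(z_0,\cdot+M_1(z_0))\in\cG$ we have
\begin{equation}\label{frozen}
\partial_tv+\tfrac12\Delta v+G(N)=e,
\end{equation}
where
$$|e(z)|\le(1+\|M\|_\infty)\,|F(z,\cdot)-F(z_0,\cdot)|_{\mathcal Y}+K\|M_1(z)-M_1(z_0)\| .$$
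Mollifying $G$ changes $e$ by an arbitrarily small uniform amount, and no constant below depends on the mollification. So we may assume that $G$ is as in (F2).

Replace $v$ by $R^{-2}v(t_0+R^2t,x_0+Rx)$, $t\in[0,1]$, and rescale $N$ and $e$ accordingly, keeping the same letters. Equation \eqref{frozen} is preserved. For $t'\le t_0+R^2$ we have $R\le2r\sqrt{1-t'}$. So the rescaled Hessian satisfies
$$\osc N(t,y;\theta)\le\Omega(2\theta r),\qquad 0<\theta\le1 .$$
Put $N_0=N(0,0)$. By \eqref{subdiv} and Lemma \ref{Le:heat},
\begin{equation}\label{sharpbounds}
\sup_{t\le1}\E(N-N_0)^\sharp(t,W_t)\le2\,\Omega(2r),\qquad
\mathcal E:=\sup_{t\le1}\E\,e^\sharp(t,W_t)\le CA_*r^\alpha .
\end{equation}

\emph{Step 2: comparison.} Let $w$ solve \eqref{hom} with $\phi=v(1,\cdot)$; this datum is admissible by (F1). The difference $d=v-w$ vanishes at $t=1$ and solves
$$\partial_td+\tfrac12\Tr((I+b)D^2d)=e,\qquad b=2\int_0^1DG(D^2w+\tau D^2d)\,d\tau\in\cB .$$
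Since $b$ is continuous, there is a weak solution of $dX=(I+b)^{1/2}(s,X)\,dW$ with $X_t=x$. It\^o's formula gives $d(t,x)=-\E\int_t^1e(s,X_s)\,ds$. By \eqref{BDG} and Lemma \ref{Le:Gauss}(i),
$$|d(t,x)|\le C\int_t^1P_{s-t}e^\sharp(s,\cdot)(x)\,ds .$$
The right-hand side is moderate in $x$, and its mean at $x=W_t$ is at most $C\mathcal E$.

Let $0<\theta\le\rho\le1/4$, $\delta=\theta^2$, $s\le\rho^2$, $|h|\le\rho$ and $y=h+W_s$. Write
$$N(s,y)=\big[N(s,y)-P_\delta N(s+\delta,\cdot)(y)\big]+D^2P_\delta d(s+\delta,\cdot)(y)+P_\delta D^2w(s+\delta,\cdot)(y).$$
The first term has norm at most $\Omega(2\theta r)$. By Lemma \ref{Le:Gauss}, the mean norm of the second is at most $C\theta^{-2}\mathcal E$. The mean distance of the third from $D^2w(0,0)$ is at most $\osc D^2w(0,0;2\rho)$. Subtracting the same identity at $s=0$, $h=0$, we obtain
\begin{equation}\label{recursion}
\osc N(0,0;\rho)\le2\osc D^2w(0,0;2\rho)+2\,\Omega(2\theta r)+C\theta^{-2}\mathcal E .
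\end{equation}
The supremum of the left-hand side over $z_0$ is $\Omega(\rho r)$.

\smallskip
\emph{Step 3: proof of {\rm(i)}.} Let $2\rho$ be the radius given by Proposition \ref{Pr:EK} for $\eps=1/32$. Define $\alpha_0$ by $(2/\rho)^{\alpha_0}=2$. Taking $M_0=N_0$ and using \eqref{sharpbounds}, we see that the first term on the right of \eqref{recursion} is at most
$$\tfrac18\Omega(2r)\le\tfrac14(\rho/2)^\alpha\Omega(2r).$$
Lemma \ref{Le:iter}, with $r_\theta=1/2$ and $B_\theta=C\theta^{-2}A_*$, gives $\Omega(r)\le C(\|M\|_\infty+A_*)r^\alpha$. Together with Lemma \ref{Le:heat}, this proves (i).

\smallskip
\emph{Step 4: proof of {\rm(ii)}.} In Step 1, replace $G$ by its tangent affine function at $N_0$. This adds at most $K_1\|N-N_0\|^2$ to $|e|$. By \eqref{subdiv},
$$(\|N-N_0\|^2)^\sharp\le\big((N-N_0)^\sharp+\Omega(2r)\big)^2 .$$
So Lemma \ref{Le:Gauss}(i) and \eqref{sharpbounds} give $\mathcal E\le CA_*r^\alpha+CK_1\Omega(2r)^2$.

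Equation \eqref{hom} is now linear with constant coefficients. By Lemma \ref{Le:lin}, applied to $D^2w-N_0$, the first term on the right of \eqref{recursion} is at most $C\rho\,\Omega(2r)$. Since $\alpha<1$, we can fix $\rho\le1/4$ with $C\rho\le\frac18(\rho/2)^\alpha$. Step 3, with exponent $\alpha\wedge\alpha_0$, bounds $\Omega$. It provides $r_\theta$, depending only on $\theta$ and the quantities listed in (ii), such that $C\theta^{-2}K_1\Omega(2r_\theta)\le\frac18(\rho/2)^\alpha$. Lemma \ref{Le:iter} applies again.
\end{proof}

The bound on the Hessian itself follows by interpolation.

\begin{Theorem}\label{Th:sup}
Under the assumptions of Theorem \ref{Th:main}{\rm(i)}, suppose also that $u$ is bounded. Then for $x\in\R^n$, $t\le1/2$ and $r\le1/4$,
$$\|D^2u(t,x)\|+r^{-\alpha}\osc D^2u(t,x;r)\le C\big(1+\|u\|_\infty+[f]'_\alpha\big),\qquad C=C(\nu,K,\alpha,A).$$
\end{Theorem}
\begin{proof}
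Let $S=\sup_{t,x}(1-t)\|M(t,x)\|$. Fix $t<1$ and put $d=(1-t)/2$. On $[t,t+d]$ we have $\|M\|\le S/d$. Rescaling this interval to $[0,1]$ does not increase $[F]_\alpha$ or $[f]'_\alpha$. Theorem \ref{Th:main}(i) gives
\begin{equation}\label{sup1}
\osc M(t,x;\theta\sqrt d)\le C\theta^\alpha(S/d+1+[f]'_\alpha),\qquad\theta\le1/2 .
\end{equation}
By Lemma \ref{Le:Gauss}(ii), $\|P_{\theta^2d}M(t+\theta^2d,\cdot)\|_\infty\le\sqrt2\,\|u\|_\infty/(\theta^2d)$. Hence
$$S\le C\theta^\alpha(S+1+[f]'_\alpha)+C\theta^{-2}\|u\|_\infty .$$
Choosing $\theta$ small bounds $S$, and then \eqref{sup1} completes the proof.
\end{proof}

\section{Examples in finite dimension}\label{S4}

\subsection{Bellman equations}

Let
\begin{equation}\label{Bell}
F(x,M)=\sup_j\big\{\tfrac12\Tr(b_j(x)M)+c_j(x)\big\},\qquad b_j(x)\in\cB,\quad|c_j(x)|\le A,
\end{equation}
where $j$ runs over any nonempty set. Assume that, for some matrix $Q\ge0$ and all $j$, $x$, $y$,
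\begin{equation}\label{BellHol}
\|b_j(x)-b_j(y)\|+|c_j(x)-c_j(y)|\le A\,|Q^{1/2}(x-y)|^\alpha .
\end{equation}

\begin{Theorem}\label{Th:Bell}
Let $\alpha\le\alpha_0$, $\lambda>0$, and let $f$ be bounded with $[f]'_\alpha<\infty$. Then \eqref{staz} has a unique solution $u\in C^2_b(\R^n)$, and
$$\|u\|_\infty+\|D^2u\|_\infty+[D^2u]_\alpha\le C\big(1+\|f\|_\infty+[f]'_\alpha\big),$$
where $C$ depends only on $\nu,K,\alpha,A,\lambda$ and a bound for $\Tr Q$.
\end{Theorem}
\begin{proof}
Existence is (F3). The maximum principle gives uniqueness and $\lambda\|u\|_\infty\le A+\|f\|_\infty$. The function $e^{-\lambda t}u(x)$ solves \eqref{evol} with datum $-e^{-\lambda t}f$, and with $c_j$ replaced by $e^{-\lambda t}c_j$ in \eqref{Bell}. Since
$$\E|Q^{1/2}(h+W_s)|^2\le(|h|^2+s)\Tr Q,$$
Hypothesis \ref{Hyp} holds with a constant depending only on $A$, $\lambda$ and $\Tr Q$. Apply Theorem \ref{Th:sup} at $t=0$.
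\end{proof}

\subsection{The Monge--Amp\`ere equation}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. Let $f$ and $g$ be $\Lambda$-Lipschitz functions such that $e^{-f}\gamma$ and $e^{-g}\gamma$ are probability measures. Let $T=D\Phi$, with $\Phi$ convex, be the Brenier map from the first to the second.

\begin{Theorem}\label{Th:MA}
We have $\Phi\in C^2(\R^n)$ and $|T(x)-x|\le2\Lambda$. There are $C_1,C_2$, depending only on $\Lambda$, such that
\begin{equation}\label{MA1}
C_1^{-1}I\le D^2\Phi\le C_1I,\qquad\|D^2\Phi-I\|\le C_2 .
\end{equation}
For every $\alpha\in(0,1)$ there is $C_3=C_3(\Lambda,\alpha)$ such that
\begin{equation}\label{MA2}
\|D^2\Phi(x)-D^2\Phi(y)\|\le C_3|x-y|^\alpha,\qquad x,y\in\R^n .
\end{equation}
\end{Theorem}

It is enough to consider smooth $f$ and $g$. Indeed, we may mollify and renormalize them; the estimates give compactness of the potentials in $C^2_{\rm loc}$, and the limit is the Brenier potential by uniqueness. For smooth data, $T$ is a smooth diffeomorphism of $\R^n$ \cite{CF}. Put
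$$\Sigma=D^2\Phi,\quad u=\Phi-\tfrac12|x|^2,\quad V=\tfrac12|x|^2+f,\quad U=\tfrac12|x|^2+g .$$
The Monge--Amp\`ere equation is
\begin{equation}\label{MA}
\log\det\Sigma=U(T)-V .
\end{equation}
Let $\cL=\Tr(\Sigma^{-1}D^2)-\langle DU(T),D\rangle$. Differentiating \eqref{MA} gives $\cL T=-DV$, while $\cL x=-DU(T)$. Therefore
\begin{equation}\label{LDu}
\cL Du=Du+Dg(T)-Df .
\end{equation}
The functions
$$\cL\Phi=n-\langle DU(T),T\rangle,\qquad\cL\langle x,T\rangle=2n-\langle DV,x\rangle-\langle DU(T),T\rangle$$
are bounded above.

The next lemma uses a doubling of variables in the manner of Ishii and Lions \cite{IL}.

\begin{Lemma}\label{Le:op}
We have $|Du|\le2\Lambda$ and $C_1^{-1}I\le\Sigma\le C_1I$, with $C_1=C_1(\Lambda)$.
\end{Lemma}
\begin{proof}
Both $\Phi$ and its Legendre transform $\Phi^*$ are finite everywhere, so both are superlinear. Hence $\langle x,T\rangle=\Phi+\Phi^*(T)$ is bounded below and grows faster than $|x|+|T|$. For a unit vector $e$ and $\eps>0$, the function $\partial_eu-\eps\langle x,T\rangle$ therefore attains its maximum. At a maximum point, \eqref{LDu} gives $\partial_eu\le2\Lambda+O(\eps)$. Letting $\eps\to0$, we get $|Du|\le2\Lambda$.

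Let $\varphi(z)=z-1-\log z$ and $p_1=4\Lambda+2$. The function $\varphi(1/(1+w))$ is increasing and unbounded for $w>0$, and behaves like $w^2/2$ near $0$. So there is $k=k(\Lambda)$ such that
\begin{equation}\label{kchoice}
\varphi\Big(\frac1{1+k\sqrt p}\Big)>4\Lambda p,\qquad0<p\le p_1 .
\end{equation}
Put $C_1=p_1e^{2k\sqrt{p_1}}$. Define $p(r)$ by $C_1r=p\,e^{2k\sqrt p}$ for $0\le r\le1$, and by $p(r)=p_1r$ for $r\ge1$. Then $p$ is continuous and $r\le p(r)\le C_1r$. On $(0,1)$ we have $rp'/p=1/(1+k\sqrt p)$. Let $\psi(r)=\int_0^rp$. We claim that
\begin{equation}\label{Breg}
B(x,h):=\Phi(x+h)-\Phi(x)-\langle T(x),h\rangle\le\psi(|h|),\qquad x,h\in\R^n .
\end{equation}
Letting $h\to0$ then gives $\Sigma\le C_1I$, and the lower bound follows by exchanging the two measures.

Write $h=re$ with $|e|=1$, $\Sigma'=\Sigma(x+h)$, and $v=T(x+h)-T(x)$. Using \eqref{MA} at $x$ and at $x+h$, we find, with $\cL$ acting on $x$,
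\begin{align*}
\cL B={}&\big[\Tr(\Sigma^{-1}\Sigma')-n-\log\det(\Sigma^{-1}\Sigma')\big]+\big[U(T+v)-U(T)-\langle DU(T),v\rangle\big]\\
&-\big[V(x+h)-V(x)-\langle DV(x),h\rangle\big].
\end{align*}
The first bracket is the sum of $\varphi$ over the eigenvalues of $\Sigma^{-1}\Sigma'$. The ratio $q=\langle\Sigma'e,e\rangle/\langle\Sigma e,e\rangle$ lies between the extreme eigenvalues, and $\varphi$ is convex and nonnegative. Hence
\begin{equation}\label{LB}
\cL B\ge\varphi(q)+\tfrac12|v|^2-2\Lambda|v|-\tfrac12r^2-2\Lambda r .
\end{equation}

Suppose \eqref{Breg} fails. We normalize $\Phi\ge0$, and note that $B\le r^2/2+4\Lambda r$. For small $\eps$, the function $B(x,h)-\psi(|h|)-\eps\Phi(x)$ has a maximum, bounded below by a positive number independent of $\eps$. At the maximum points, $r$ stays in a compact subset of $(0,\infty)$ and $\eps\Phi(x)$ stays bounded. Since $|Du|\le2\Lambda$, it follows that $\eps T(x)\to0$. The conditions for a maximum give
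$$v=p(r)e,\qquad v-\Sigma h=\eps T(x),\qquad\cL B\le\eps\cL\Phi\le O(\eps).$$
In particular $\langle\Sigma e,e\rangle=p(r)/r+o(1)$. Let $r\to r_*$ along a sequence $\eps\to0$, and put $p_*=p(r_*)$.

If $r_*\ge1$, then \eqref{LB} gives $(p_*+r_*)(p_*-r_*-4\Lambda)\le0$. This is false, because $p_*-r_*=(4\Lambda+1)r_*$.

If $r_*<1$, the second order condition in $h$ gives $\langle\Sigma'e,e\rangle\le p'(r)$. So $\limsup q\le1/(1+k\sqrt{p_*})$. As $\varphi$ decreases on $(0,1)$ and $r_*\le p_*$, inequality \eqref{LB} gives $\varphi(1/(1+k\sqrt{p_*}))\le4\Lambda p_*$. This contradicts \eqref{kchoice}.
\end{proof}

For the Hilbert--Schmidt bound we use the Hessian metric $\Sigma$, following Calabi \cite{Cal} and Kolesnikov \cite{Ko}. The natural weight would bring second derivatives of $f$ and $g$ into the curvature, so we choose another one.

\begin{Lemma}\label{Le:HS}
We have $\|D^2u\|\le C_2(\Lambda)$.
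\end{Lemma}
\begin{proof}
In this proof constants depend only on $\Lambda$. By Lemma \ref{Le:op} the Riemannian metric $\Sigma$ is complete. Denote its inverse by $(\Sigma^{ij})$, sum over repeated indices, and put $\mathfrak g_{ij}=\Sigma^{ab}\Sigma^{cd}\Phi_{iac}\Phi_{jbd}$. The Ricci tensor and the covariant Hessian are \cite{Cal,Ko}
$${\rm Ric}_{ij}=\tfrac14\mathfrak g_{ij}-\tfrac14\Phi_{ijk}\Sigma^{kl}\partial_l\log\det\Sigma,\qquad
\nabla^2_{ij}\phi=\phi_{ij}-\tfrac12\Phi_{ijk}\Sigma^{kl}\phi_l .$$
By \eqref{MA}, $\Sigma^{-1}D\log\det\Sigma=T+Dg(T)-\Sigma^{-1}(x+Df)$. For $\Pi=(|x|^2+|T|^2)/4$ we compute
$$\nabla^2_{ij}\Pi=\tfrac12(I+\Sigma^2)_{ij}+\tfrac14\Phi_{ijk}(T-\Sigma^{-1}x)_k .$$
Hence
$${\rm Ric}_{ij}+\nabla^2_{ij}\Pi=\tfrac14\mathfrak g_{ij}+\tfrac12(I+\Sigma^2)_{ij}+\tfrac14\Phi_{ijk}\zeta_k,\qquad\zeta=\Sigma^{-1}Df-Dg(T).$$
By the Cauchy--Schwarz inequality, $|\Phi_{ijk}\xi_i\xi_j\zeta_k|\le\mathfrak g(\xi,\xi)^{1/2}|\xi|_\Sigma|\zeta|_\Sigma$. Therefore
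$${\rm Ric}+\nabla^2\Pi\ge-\tfrac1{16}|\zeta|_\Sigma^2\,\Sigma\ge-C\,\Sigma .$$

The weighted Laplacian of the metric $\Sigma$ with weight $e^{-\Pi}$ is
$$\cL'=\cL+\tfrac12\langle Dg(T)+\Sigma^{-1}Df,D\rangle .$$
Its semigroup $\mathcal P_t$ is conservative. By the reverse local Poincar\'e inequality \cite[Thm.~4.7.2]{BGL}, for bounded $\phi$ and $t\le1$,
$$|D\mathcal P_t\phi|^2\le C_1|\nabla\mathcal P_t\phi|_\Sigma^2\le Ct^{-1}\mathcal P_t(\phi^2).$$
Summing over components, we get $\|D\mathcal P_t\phi\|\le Ct^{-1/2}\|\phi\|_\infty$ for vector valued $\phi$.

By \eqref{LDu} and Lemma \ref{Le:op}, both $|Du|$ and $|\cL'Du|$ are at most $C$; here only the operator norm of $D^2u$ is used. It\^o's formula gives $Du=\mathcal P_1Du-\int_0^1\mathcal P_t\cL'Du\,dt$. Differentiating, we obtain $\|D^2u\|\le C+C\int_0^1t^{-1/2}dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:MA}]
Only \eqref{MA2} remains. Put $v=-u$, $N=D^2v$, and
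$$\chi=-\tfrac12\big(\tfrac12|Du|^2+g(T)-f\big).$$
By Lemma \ref{Le:op}, $|D\chi|\le C(\Lambda)$. Equation \eqref{MA} reads
\begin{equation}\label{MAOU}
\tfrac12\Delta v-\tfrac12\langle x,Dv\rangle-\tfrac12\big[\log\det(I-N)+\Tr N\big]=\chi .
\end{equation}
Define
$$G(N)=\max\Big\{\tfrac12\Tr(bN)-\tfrac12\big[\Tr b-\log\det(I+b)\big]:\ C_1^{-1}I\le I+b\le C_1I,\ \|b\|\le C_1C_2\Big\}.$$
Then $G(0)=0$, and $G\in\cG$ with $\nu=1/C_1$ and $K=C_1C_2$. On the constraint set the function $\Tr b-\log\det(I+b)$ has Hessian at least $C_1^{-2}$. So $DG$ is Lipschitz, with a constant depending only on $\Lambda$.

At $N=D^2v(x)$ the unconstrained maximizer is $b=\Sigma(x)^{-1}-I$, and it is admissible by \eqref{MA1}. Hence $G(D^2v)$ equals the third term on the left of \eqref{MAOU}.

We now remove the drift. For $t\in[0,1]$ put $\tau=1+t$ and $\hat v(t,y)=v(y/\sqrt\tau)$. Then
$$\partial_t\hat v+\tfrac12\Delta\hat v+\tau^{-1}G(\tau D^2\hat v)=\tau^{-1}\chi(y/\sqrt\tau).$$
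The operator does not depend on $y$, and it is Lipschitz in $t$ with values in $\mathcal Y$. The datum is Lipschitz in $y$. So Hypothesis \ref{Hyp} holds for every $\alpha<1$, with constants depending only on $\Lambda$. Theorem \ref{Th:main}(ii), at $t=0$, gives \eqref{MA2} for $|x-y|\le1/2$. For larger distances it follows from \eqref{MA1}.
\end{proof}

\section{Examples in infinite dimension}\label{S5}

Let $\cX$ be a separable Hilbert space, and let $Q$ be an injective, positive, trace class operator on it. Let $H=Q^{1/2}(\cX)$ be the Cameron--Martin space of $\gamma=\mathcal N(0,Q)$. We fix an orthonormal basis $(e_i)$ of $H$ made of eigenvectors of $Q$. We let $\pi_n$ be the orthogonal projection onto the span of $e_1,\dots,e_n$, which we identify with $\R^n$. In these coordinates the norm of $\cX$ is $|Q^{1/2}\cdot|$.

Now $W$ is the $\cX$-valued Wiener process with covariance $tQ$, and $P_t$ is its semigroup. As in \cite{LR}, the Gross Laplacian $L$ is defined in $C_b(\cX)$ by $R(\lambda,L)\phi=\int_0^\infty e^{-\lambda t}P_t\phi\,dt$. The spaces $C^\alpha_H(\cX)$ and $C^2_H(\cX)$ consist of the bounded continuous functions that are, respectively, $\alpha$-H\"older continuous along $H$, or twice Gateaux differentiable along $H$ with bounded continuous directional derivatives. We write $BUC$ for bounded uniformly continuous functions.

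The space $\cS$ now consists of the symmetric Hilbert--Schmidt operators on $H$, and $\cB$ is defined by \eqref{struct}. The seminorm $[\cdot]_\alpha$ is defined as before, with $h\in H$. Lemma \ref{Le:Gauss}(ii) holds with $D_H$ in place of $D$, with the same proof.

\subsection{Bellman equations for the Gross Laplacian}

\begin{Theorem}\label{Th:Gross}
Let $F$ be given by \eqref{Bell} on $\cX\times\cS$. Assume that, for some $\alpha\le\alpha_0(\nu,K)$ and all $j$, $x$, $y$,
$$\|b_j(x)-b_j(y)\|+|c_j(x)-c_j(y)|\le A\,|x-y|_\cX^\alpha .$$
Then for every $\lambda>0$ and $f\in BUC(\cX)\cap C^\alpha_H(\cX)$ there is a unique $u\in D(L)\cap C^2_H(\cX)$, with $D^2_Hu\in BUC(\cX;\cS)$, such that
$$\lambda u(x)-Lu(x)-F(x,D_H^2u(x))=f(x),\qquad x\in\cX .$$
Moreover, with $C$ depending only on $\nu,K,\alpha,A,\lambda$ and $\Tr Q$,
$$\|u\|_\infty+\|D_H^2u\|_\infty+[D_H^2u]_\alpha\le C\big(1+\|f\|_{C^\alpha_H(\cX)}\big).$$
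\end{Theorem}

\begin{proof}
\emph{Existence.} Restrict $f$ and $c_j$ to $\R^n$, and replace $b_j$ by its compression to $\R^n$. Then \eqref{Bell} and \eqref{BellHol} hold uniformly in $n$. Let $u_n$ be the solution given by Theorem \ref{Th:Bell}, extended to $\cX$ by composition with $\pi_n$, and put $M_n=D^2_Hu_n$. These functions satisfy the stated estimate uniformly in $n$, and
\begin{equation}\label{un}
u_n=R(\lambda,L)\big[F(\pi_n\cdot,M_n)+f\circ\pi_n\big].
\end{equation}
Let $\omega_f$ be the modulus of continuity of $f$. The maximum principle in $\R^n$, applied to $u_n$ and its translates, gives
$$\lambda|u_n(x+y)-u_n(x)|\le A(1+\|M_n\|_\infty)|y|_\cX^\alpha+\omega_f(|y|_\cX).$$
So a subsequence of $(u_n)$ converges pointwise to some $u\in BUC(\cX)$.

Fix $s\in(0,1]$. By Lemma \ref{Le:Gauss}(ii), the functions $D_H^2P_su_n$ converge pointwise in $\cS$ along this subsequence, and they are uniformly equicontinuous. On the other hand,
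$$\|M_n-D_H^2P_su_n\|_\infty=\|M_n-P_sM_n\|_\infty\le[M_n]_\alpha\,s^{\alpha/2}.$$
Hence $M_n$ converges pointwise in $\cS$ to some $M\in BUC(\cX;\cS)$, which inherits the estimate. Passing to the limit in Taylor's formula along $H$, we see that $u\in C^2_H(\cX)$ and $D_H^2u=M$. Dominated convergence in \eqref{un} gives $u=R(\lambda,L)[F(\cdot,M)+f]$, which is the equation.

\smallskip
\emph{Uniqueness.} For $b\in\cB$ put $W^b_s=W_s+((I+b)^{1/2}-I)W_s$. The second term is a well defined $H$-valued Gaussian vector, with second moment at most $K^2s$. If $v$ is a solution in the stated class, then $v$ and $Lv$ belong to $BUC(\cX)$, and
$$P_sv-v=\int_0^sP_rLv\,dr,\qquad
\E v(x+W_s^b)-P_sv(x)=\frac s2\int_0^1\E\Tr\big(b\,D_H^2v(x+W_s^{\tau b})\big)\,d\tau .$$
For $b$ of finite rank, the second identity is the usual formula for differentiating a Gaussian integral with respect to its covariance. The general case follows by approximating $b$ in $\cS$. Thus, as $s\to0$,
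$$s^{-1}\big(\E v(x+W_s^b)-v(x)\big)\longrightarrow Lv(x)+\tfrac12\Tr(bD_H^2v(x)),$$
uniformly in $x\in\cX$ and $b\in\cB$.

Let $d=u-v$ and $\eps>0$. For each $x$, choose $j$ that is $\eps$-optimal in $F(x,D_H^2u(x))$. For some $s>0$ independent of $x$,
$$\lambda d(x)\le Ld(x)+\tfrac12\Tr(b_j(x)D_H^2d(x))+\eps\le s^{-1}(\sup d-d(x))+2\eps .$$
Letting $d(x)\to\sup d$ gives $\lambda\sup d\le2\eps$. So $u\le v$, and by symmetry $u=v$.
\end{proof}

\subsection{Optimal transport on the Wiener space}

Let $f$ and $g$ be Borel functions on $\cX$ such that
$$|f(x+h)-f(x)|\le\Lambda|h|_H,\qquad|g(x+h)-g(x)|\le\Lambda|h|_H,\qquad x\in\cX,\ h\in H .$$
Assume that $\mu=e^{-f}\gamma$ and $\mu'=e^{-g}\gamma$ are probability measures. We use the theorem of Feyel and \"Ust\"unel \cite[Thm.~4.1]{FU}: if $\mu\ll\gamma$ and the optimal cost for $|x-y|_H^2$ is finite, then the optimal plan is unique and is induced by a map $T=I+S$.

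\begin{Theorem}\label{Th:Wiener}
The optimal cost between $\mu$ and $\mu'$ is finite, $|S|_H\le2\Lambda$, and $S\in W^{1,2}(\gamma;H)$. With the constants of Theorem \ref{Th:MA}, we have $\gamma$-a.e.
$$D_HS\in\cS,\qquad C_1^{-1}I\le I+D_HS\le C_1I,\qquad\|D_HS\|\le C_2 .$$
For every $\alpha\in(0,1)$ and $h\in H$,
$$\|D_HS(x+h)-D_HS(x)\|\le C_3|h|_H^\alpha\qquad\text{for $\gamma$-a.e. }x .$$
\end{Theorem}

\begin{proof}
Let $e^{-f_n}$ and $e^{-g_n}$ be the conditional expectations of $e^{-f}$ and $e^{-g}$ under $\gamma$, given $\pi_n$. They converge to $e^{-f}$ and $e^{-g}$ in $L^1(\gamma)$, and $f_n$, $g_n$ are $\Lambda$-Lipschitz on $\R^n$. Let $I+S_n$ be the corresponding Brenier map, extended by the identity in the remaining coordinates. Theorem \ref{Th:MA} gives all the stated bounds for $S_n$.

The associated plans are tight, because their marginals converge. Their costs are at most $4\Lambda^2$. They are also at most the optimal cost between $\mu$ and $\mu'$, since $\pi_n$ is a contraction of $H$. By lower semicontinuity, every limit point is an optimal plan of finite cost. By uniqueness, the plans converge to the one induced by $T$.

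It follows that $S_n\to S$ weakly$^*$ in $L^\infty(\gamma;H)$. Since $D_HS_n$ is bounded, $S\in W^{1,2}(\gamma;H)$ and $D_HS_n\to D_HS$ weakly$^*$ in $L^\infty(\gamma;\cS)$. This convergence is preserved by translations along $H$, by the Cameron--Martin theorem. All the stated bounds define weakly$^*$ closed convex sets, so they pass to the limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGP} S. Athreya, R. Bass, M. Gordina, E. Perkins, \emph{Infinite dimensional stochastic differential equations of Ornstein--Uhlenbeck type}, Stochastic Process. Appl. 116 (2006), 381--406.

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BK} V. Bogachev, A. Kolesnikov, \emph{Sobolev regularity for the Monge--Amp\`ere equation in the Wiener space}, Kyoto J. Math. 53 (2013), 713--738.

\bibitem{C1} L. Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989), 189--213.

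\bibitem{C2} L. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CS} L. Caffarelli, L. Silvestre, \emph{On the Evans--Krylov theorem}, Proc. Amer. Math. Soc. 138 (2010), 263--265.

\bibitem{Cal} E. Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens}, Michigan Math. J. 5 (1958), 105--126.

\bibitem{CDP} P. Cannarsa, G. Da Prato, \emph{Infinite-dimensional elliptic equations with H\"older-continuous coefficients}, Adv. Differential Equations 1 (1996), 425--452.

\bibitem{CL} S. Cerrai, A. Lunardi, \emph{Schauder theorems for Ornstein--Uhlenbeck equations in infinite dimension}, J. Differential Equations 267 (2019).

\bibitem{CF} D. Cordero-Erausquin, A. Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. 39 (2019), 7101--7112.

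\bibitem{Ev} L. C. Evans, \emph{Classical solutions of fully nonlinear, convex, second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982), 333--363.

\bibitem{FGS} G. Fabbri, F. Gozzi, A. \'Swi\k{e}ch, \emph{Stochastic Optimal Control in Infinite Dimension}, Springer, 2017.

\bibitem{FMS} M. Fathi, D. Mikulincer, Y. Shenfeld, \emph{Transportation onto log-Lipschitz perturbations}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{FU} D. Feyel, A. S. \"Ust\"unel, \emph{Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space}, Probab. Theory Related Fields 128 (2004), 347--385.

\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{Ko} A. Kolesnikov, \emph{Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures}, Discrete Contin. Dyn. Syst. 34 (2014), 1511--1532.

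\bibitem{Kr} N. V. Krylov, \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, 1987.

\bibitem{KS} A. Kulik, M. Scheutzow, \emph{Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach}, Ann. Probab. 48 (2020).

\bibitem{Le} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. H. Poincar\'e Probab. Statist. 49 (2013), 885--899.

\bibitem{Li} P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions, Part I}, Acta Math. 161 (1988), 243--278.

\bibitem{LR} A. Lunardi, M. R\"ockner, \emph{Schauder theorems for a class of (pseudo-)differential operators on finite and infinite dimensional state spaces}, J. London Math. Soc. 104 (2021).

\bibitem{PZ} E. Priola, L. Zambotti, \emph{New optimal regularity results for infinite-dimensional elliptic equations}, Boll. Unione Mat. Ital. (8) 3-B (2000), 411--429.

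\bibitem{Sa} M. V. Safonov, \emph{Classical solution of second-order nonlinear elliptic equations}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 1272--1287.

\bibitem{Wa} L. Wang, \emph{On the regularity theory of fully nonlinear parabolic equations II}, Comm. Pure Appl. Math. 45 (1992), 141--178.

\end{thebibliography}

\end{document}
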